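\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\title{Homogenization of Hamilton-Jacobi equations in random media:\\ weak defects of codimension larger than two are invisible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

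\begin{abstract}
We consider convex Hamilton-Jacobi equations of eikonal type in a Poissonian medium, perturbed in a microscopic neighborhood of a set $\cM\subset\R^d$. In a homogeneous medium, any increase of the speed along a segment changes the homogenized problem. We prove that disorder screens such defects. If $d\ge5$ and $\cM$ is any set of Assouad codimension larger than two, then every perturbation below a positive threshold leaves the limit unchanged, and shortens the microscopic travel times by at most a logarithm. The same holds for finite unions of lines in $\R^4$. The perturbation may depend on the medium. We assume no symmetry, no smallness of the disorder and no curvature of the limit shape. For a half-line, we deduce that the limit passes from the unperturbed equation to a stratified problem at a positive and finite strength of the defect.
\end{abstract}

\section{Introduction}

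A defect of microscopic thickness can have a macroscopic effect on a first order Hamilton-Jacobi equation, because optimal trajectories may follow it for a long time. The limit is then a \emph{stratified} problem in the sense of A.~Bressan and Y.~Hong \cite{BH} and of G.~Barles and E.~Chasseigne \cite{BC}: the submanifolds that carry the defect receive Hamiltonians of their own. Y.~Achdou and C.~Le~Bris obtained such limits for a point defect in \cite{AL1}, and for defects near a half-line or a line of the plane in \cite{AL2}. Their background is periodic or homogeneous, as in the theory of defects initiated in \cite{BLL}. Repulsive perturbations often leave the limit unchanged, see \cite{CLS,BDL}. Attractive ones behave differently. In a homogeneous background, an increase of the speed along a segment is visible in the limit, however small it is and whatever the codimension.

In this article we ask which strata survive when the background is random. The answer is not obvious. By following the defect, a trajectory gives up favorable fluctuations located elsewhere. It may, however, visit the defect only where this is cheap, and any positive density of such visits changes the limit. We consider
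\[
\alpha u_\eps+H_\eps(x,Du_\eps)=f(x)\quad\text{in }\R^d,
\]
where $H_\eps(x,p)$ equals a random Hamiltonian $H(x/\eps,p)$ except within distance $O(\eps)$ of a set $\cM$. Three situations are treated.
\begin{description}
\item[Case 1] $d\ge5$ and $\cM$ has Assouad codimension larger than two. This includes flat or curved strata of any dimension up to $d-3$, meeting at arbitrary angles, as well as fractal sets. All sufficiently weak defects are invisible (Theorems \ref{th:main} and \ref{th:metric}).
\item[Case 2] $d=4$ and $\cM$ lies in a finite union of lines. The conclusion is the same (Theorem \ref{th:four}).
\item[Case 3] $d\ge4$, $\cM$ is a half-line as in \cite{AL2}, and the strength $\delta$ of the defect is arbitrary. The limit solves a stratified problem, which differs from the unperturbed one exactly when $\delta$ exceeds some $\delta_c\in(0,\infty)$ (Theorem \ref{th:transition}).
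\end{description}
Assouad codimension larger than two is also a condition under which Hardy's inequality holds, see \cite{Le}, so that a weak potential near $\cM$ cannot bind a Brownian particle. Here the equation contains no diffusion, and the disorder plays its role.

When $\cM$ is a line, the question is the columnar defect problem of first-passage percolation, see \cite{ADS}. Physicists predict a zero threshold in the plane and a positive one in higher dimensions \cite{TL,HN}. R.~Basu, V.~Sidoravicius and A.~Sly \cite{BSS} proved that the threshold vanishes in two exactly solvable planar models. Further results are \c1{AY} for planar directed polymers, and \cite{BSV}, where a positive threshold is found in a particular randomized growth model. We know of no published proof of a positive threshold in first-passage percolation with finite range of dependence. Defects of codimension one or two, such as a line in $\R^3$, are not covered by our results.

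The proof uses no correctors. It combines local modifications of the medium, in the tradition of \cite{BK} (see also \cite{DEP}), with shears that preserve the Poisson process. Y.~Bakhtin and D.~Dow \cite{BD} used such shears to prove that limit shapes are differentiable. We apply one shear per contact with the defect, and count the resulting optimal paths through Minty's parametrization of monotone graphs \cite{Mi}, as in Dudley's approximation of convex bodies \cite{Du}.

Section \ref{sec:setting} gives the setting and the results in Case 1, which are proved in Section \ref{sec:proof}. Section \ref{sec:gen} deals with Cases 2 and 3. An auxiliary lemma on value functions is placed in the appendix.

\section{Weak defects near a set of codimension larger than two}\label{sec:setting}

\subsection{Setting and assumptions}\label{sec:ass}

Throughout, $B(y,r)$ is a closed ball and $B_r=B(0,r)$.

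\paragraph{The background.} Let $\omega$ be a Poisson process on $\R^d\times[0,1]$ of constant positive intensity. Let $\varphi\in C^2(\R^d;[0,1])$ vanish outside $B_1$, with $\varphi(0)=1$. Each point $(X,m)\in\omega$ represents an inclusion with center $X$ and amplitude $m$, and we set
\[
\xi(y)=\max_{(X,m)\in\omega}m\,\varphi(y-X).
\]
Let $\sigma:[0,1]\times\R^d\to\R$ have the following properties:
\begin{enumerate}
\item $\sigma(t,\cdot)$ is convex and positively $1$-homogeneous, and $\Lambda^{-1}|v|\le\sigma(t,v)\le\Lambda|v|$ for some $\Lambda\ge1$;
\item on $\{v\ne0\}$, $\sigma$ is of class $C^2$ and $\partial_t\sigma<0$.
\end{enumerate}
The background Hamiltonian is
\[
H(y,p)=\max\{-p\cdot v:\ \sigma(\xi(y),v)\le1\}.
\]
An example is $H(y,p)=(1+c\,\xi(y))|p|$ with any $c>0$. Neither $\varphi$ nor $\sigma(t,\cdot)$ needs to be radial or even.

The travel time of a Lipschitz path $\gamma$ is $A(\gamma)=\int\sigma(\xi(\gamma),\gamma')$. Its minimum over the paths from $x$ to $y$ is denoted by $T(x,y)$, and the minimizers are called \emph{geodesics}. By stochastic homogenization \cite{So,RT,ACS}, there is a deterministic, convex, positively $1$-homogeneous function $\mu$ such that, almost surely,
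\begin{equation}\label{eq:shape}
\eps T(x/\eps,y/\eps)\to\mu(y-x)\quad\text{locally uniformly as }\eps\to0 .
\end{equation}
The effective Hamiltonian is $\overline H(p)=\max\{-p\cdot v:\mu(v)\le1\}$.

\paragraph{The defect.} Let $\cM\subset\R^d$ be a deterministic closed set. We assume that, for some $s\ge0$ and $C_\cM\ge1$,
\begin{equation}\label{eq:assouad}
\cM\cap B(y,R)\ \text{ is covered by at most }C_\cM(R/r)^s\text{ balls of radius }r,\quad\text{for all }y\text{ and }0<r\le R.
\end{equation}
The infimum of such $s$ is the Assouad dimension of $\cM$. A finite union of compact $C^1$ submanifolds and of polyhedra, bounded or not, of dimension at most $s$ satisfies \eqref{eq:assouad}.

Fix $R_0>0$. Let $H_\eps(x,p)$ be convex and positively $1$-homogeneous in $p$, and Lipschitz in $x$ uniformly for $|p|=1$, with a constant that may depend on $\eps$. We call $(H_\eps)$ a \emph{defect of strength at most $\delta$} if, for some $c_0>0$ independent of $\eps$,
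\begin{equation}\label{eq:defect}
\begin{aligned}
&H_\eps(x,p)=H(x/\eps,p)&&\text{if }\dist(x,\cM)>\eps R_0,\\
&c_0|p|\le H_\eps(x,p)\le(1+\delta)H(x/\eps,p)&&\text{everywhere.}
\end{aligned}
\end{equation}
Given $\alpha>0$ and $f\in{\rm BUC}(\R^d)$, let $u_\eps$ and $\overline u$ be the bounded viscosity solutions of
\begin{equation}\label{eq:hj}
\alpha u_\eps+H_\eps(x,Du_\eps)=f\qquad\text{and}\qquad\alpha\overline u+\overline H(D\overline u)=f\qquad\text{in }\R^d.
\end{equation}

\subsection{Main results}

\begin{theorem}\label{th:main}
Let $d\ge5$ and assume \eqref{eq:assouad} with $s<d-2$. There is $\delta_*>0$, depending only on the law of the background and on $s$, $C_\cM$, $R_0$, such that the following holds almost surely. For every defect of strength at most $\delta_*$ and all $\alpha$ and $f$, the functions $u_\eps$ converge locally uniformly to $\overline u$ as $\eps\to0$.
\end{theorem}

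This is a consequence of a much more precise microscopic estimate. Let $\Omega=\{y:\dist(y,\cM)\le R_0\}$. For $0\le\delta\le1/2$, let $T^\delta(x,y)$ be the minimum, over the paths from $x$ to $y$, of
\[
\int\bigl(1-\delta\mathbf 1_\Omega(\gamma)\bigr)\,\sigma(\xi(\gamma),\gamma').
\]

\begin{theorem}\label{th:metric}
Under the assumptions of Theorem \ref{th:main}, there are $\delta,c,C>0$, with the same dependence as $\delta_*$, such that for all $N\ge1$ and $t\ge0$,
\begin{equation}\label{eq:metric}
\PP\Bigl(\sup_{x,y\in B_N}\bigl(T(x,y)-T^\delta(x,y)\bigr)>t\Bigr)\le CN^{2d}e^{-ct}.
\end{equation}
In particular, this supremum is almost surely $O(\log N)$.
\end{theorem}

\begin{remark}
Apart from \eqref{eq:defect}, the defect has no structure, and it may be chosen after observing $\omega$. Only the set $\cM$ must be fixed in advance. This last requirement is essential, since a defect placed along a geodesic always shortens it by a fixed proportion.
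\end{remark}

\section{Proof of Theorems \ref{th:main} and \ref{th:metric}}\label{sec:proof}

\subsection{Known facts and notation}

Paths are parametrized by arc length, and $|\gamma\cap E|$ is the length of the part of $\gamma$ that lies in $E$. Set $Q=2\Lambda^2$. A path is \emph{regular} if $|u-u'|\le Q|\gamma(u)-\gamma(u')|$ for all $u,u'$. A regular path satisfies
\begin{equation}\label{eq:regular}
|\gamma\cap B(y,R)|\le2QR\qquad\text{for all }y,R.
\end{equation}
Minimizers for $T$ and $T^\delta$ exist by lower semicontinuity. Comparison with segments shows that they are regular.

The \emph{excess} of a path from $x$ to $y$ is $\exc(\gamma)=A(\gamma)-T(x,y)\ge0$. The excesses of non-overlapping subarcs of $\gamma$ add up to at most $\exc(\gamma)$, as one sees by replacing these subarcs with geodesics. The probability $\PP$ is completed, so that the events below, which involve a quantifier over paths, are measurable.

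Since $d\ge5$, we may increase $s$ and assume that $2\le s<d-2$. Let $\Sigma$ be a maximal $1$-separated subset of $\cM$, and $R_1=R_0+1$. Then
\begin{equation}\label{eq:count}
\Omega\subset\bigcup_{z\in\Sigma}B(z,R_1),\qquad\#\bigl(\Sigma\cap B(y,R)\bigr)\le CR^s\quad\text{for }R\ge1.
\end{equation}
We fix
\[
\vartheta=\min\Bigl(\frac12,\frac{d-s-2}4\Bigr),\qquad\kappa=\frac{\vartheta}{10d}.
\]
The constants $c,C$ depend only on the quantities listed in Theorem \ref{th:main}. A large number $K$ is chosen last, and $c,C$ never depend on it.

\subsection{The strategy of proof}

\begin{enumerate}
\item In Subsection \ref{sec:trees}, we describe the contacts of a path with $\Omega$ by points $z_i$ with scales $\ell_i\ge K$.
\item In Subsection \ref{sec:robust}, we add a few inclusions along the path near its contacts. Afterwards, \emph{every} nearly optimal path must visit most of these contacts. The cost in probability is only $\prod\ell_i^{\kappa}$.
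\item In Subsection \ref{sec:proj}, we choose a projection and record part of the projected positions of the $z_i$. There are about $\prod\ell_i^{1+\kappa}$ possible records, whatever the dimension of $\cM$. A record is enough to build one shear for each contact.
\item In Subsection \ref{sec:shears}, we show that, in any fixed medium, the proportion of shears that put the contacts on $\Sigma$ is about $\prod\ell_i^{-(d-s)/2}$.
\item Since $(d-s)/2>1$, the sum over all scales converges, and we conclude in Subsection \ref{sec:end}.
\end{enumerate}

\subsection{Configurations of contacts}\label{sec:trees}

Fix $x,y\in\R^d$.

\begin{definition}
A \emph{skeleton} is an ordered forest with two roots and $k\ge1$ other vertices. Each non-root vertex $i$ has a scale $\ell_i\in\{K,2K,4K,\dots\}$, strictly smaller than the scale of its parent $p(i)$. The roots have scale $+\infty$.

A \emph{configuration} $Z$ on a skeleton places the roots at $x$ and $y$ and the other vertices at points $z_i\in\Sigma$. We require that some regular path from $x$ to $y$ meets all the balls $B(z_i,R_1)$, and that for each non-root $i$,
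\[
|z_i-z_{p(i)}|\le2\ell_i,\qquad|z_i-z_j|\ge\min(\ell_i,\ell_j)\quad\text{for all }j\ne i.
\]
\end{definition}

Unless roots are mentioned, indices run over the non-root vertices. We set
\[
L_i=\log\ell_i,\qquad W(I)=\sum_{i\in I}L_i,\qquad W=\sum_iL_i\ge k\log K,
\]
and call $W(I)$ the \emph{weight} of $I$. By \eqref{eq:count}, a skeleton carries at most $C^ke^{dW}$ configurations.

Given $\delta_1>0$, let $E_Z$ be the event that some regular path $\gamma$ from $x$ to $y$ meets all the balls $B(z_i,R_1)$ and satisfies $\exc(\gamma)\le\delta_1W$. Our goal is the following estimate.

\begin{proposition}\label{prop:main}
There is $\delta_1>0$ such that, for $K$ large, for all $x,y$ and every skeleton,
\[
\sum_Z\PP(E_Z)\le C^ke^{-\vartheta W}.
\]
\end{proposition}

\subsection{Making the contacts robust}\label{sec:robust}

We say that a path \emph{visits} $i$ if it meets $B(z_i,2L_i)$, and that it \emph{misses} $i$ otherwise. Let $F_Z$ be the event that every path from $x$ to $y$ with excess at most $k$ misses a set of weight at most $\kappa W$.

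\begin{lemma}\label{lem:robust}
There is $\delta_1>0$ such that, for $K$ large, $\ \PP(E_Z)\le e^{\kappa W}\PP(F_Z)+e^{-(d+1)W}$.
\end{lemma}

\begin{proof}
We choose a small $\eta$, then a large $\Delta>4Q$, then $\delta_1$, and finally $K$. Let $\omega\in E_Z$ and let $\gamma$ be a corresponding path. For each $i$, let $I_i$ be a parameter interval of length $L_i$ that ends at a time when $\gamma$ is in $B(z_i,R_1)$. Such an interval exists, and $\gamma(I_i)$ is at distance at least $K/2$ from $x$ and $y$, because $z_i$ is at distance at least $\ell_i$ from both.

\emph{(i) The intervals overlap little.} Suppose that $j\ne i$, $\ell_j\le\ell_i$ and $I_j\cap I_i\ne\emptyset$. Then $\ell_j\le|z_i-z_j|\le3L_i$. The right endpoints of those $I_j$ that have a given scale $\ell$ are $\ell/2$-separated, so there are at most $9L_i/\ell$ of them. Summing over the scales, all these $j$ have total weight at most $L_i$ if $K$ is large. By selecting disjoint intervals in order of decreasing length, we deduce that for every set $I$ of vertices,
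\begin{equation}\label{eq:overlap}
\Bigl|\bigcup_{i\in I}I_i\Bigr|\ge W(I)/2 .
\end{equation}

\emph{(ii) The path can be improved at most times.} Call $(X,m)\in\omega$ \emph{high} if $m>1-\eta$. Call a time $u$ \emph{saturated} if $B(\gamma(u),2)$ contains the center of a high point. Rounding $\gamma$ to $\Z^d$ at unit time steps in each $I_i$ gives one of at most $e^{CW}$ families of lattice walks. Each family determines a set of volume at most $CW$ that contains the $2$-neighborhood of $\bigcup_i\gamma(I_i)$.

A Poisson variable of mean $\lambda$ is at least $a>0$ with probability at most $(e\lambda/a)^a$. Hence the probability that one of these sets contains $\kappa W/(16Q)$ high points or more is at most
\[
e^{CW}(C\eta)^{\kappa W/(16Q)}\le e^{-(d+1)W}
\]
for $\eta$ small. We discard this event. By \eqref{eq:regular}, the saturated times in $\bigcup_iI_i$ then have measure at most $\kappa W/4$.

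Take a maximal $\Delta$-separated set of unsaturated times in $\bigcup_iI_i$, and call its elements \emph{sites}. There are at most $W/\Delta+k$ sites. An unsaturated time of $I_i$ at distance at least $\Delta$ from the ends of $I_i$ is within $\Delta$ of a site in $I_i$. With \eqref{eq:overlap}, this gives
\begin{equation}\label{eq:sites}
W(I)>\kappa W\quad\Longrightarrow\quad\bigcup_{i\in I}I_i\ \text{ contains at least }\ \frac{\kappa W}{8\Delta}-k\ \text{ sites.}
\end{equation}

\emph{(iii) The modification.} Fix $r_0\le1/2$ with $\varphi\ge1-\eta/4$ on $B_{2r_0}$, and tile $\R^d$ with cubes of diameter $r_0$. Let $\cC$ be the family of the cubes that contain $\gamma(u)$ for some site $u$. For each $\square\in\cC$, the set $\square\times[1-\eta/4,1]$ contains no point of $\omega$. Add one point anywhere in each of these sets, and denote with a tilde the quantities in the new medium.

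For a site $u$, we have $\xi\le1-\eta$ and $\widetilde\xi\ge1-\eta/2$ on $\gamma([u-r_0,u+r_0])$. The travel time of this arc therefore decreases by at least a constant $g_0=g_0(\eta)>0$. The medium is unchanged outside the balls $U_u=B(\gamma(u),2)$, which are disjoint because $\Delta>4Q$. For the initial and final times $u$ of $\gamma$, we set $U_u=\{\gamma(u)\}$.

We claim that $\widetilde\omega\in F_Z$. Let $\beta$ be a path from $x$ to $y$ that misses a set $I$ with $W(I)>\kappa W$. For $i\in I$, $\beta$ meets no $U_u$ with $u\in I_i$. Consider its last passage in a set $U_u$ with $u<\min I_i$, and its next passage in a set $U_{u'}$ with $u'>\max I_i$. Between these two passages, $\beta$ describes an arc $\beta_i$ that avoids all the sets $U$. Therefore $\widetilde A(\beta_i)=A(\beta_i)\ge T(\gamma(u),\gamma(u'))-4\Lambda$. On the other hand, the endpoints of $\beta_i$ can be joined through $\gamma|_{[u,u']}$. It follows that
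\begin{equation}\label{eq:excursion}
\widetilde\exc(\beta_i)\ge g_0\,\#\{\text{sites in }(u,u')\}-\exc(\gamma|_{[u,u']})-8\Lambda .
\end{equation}
Two arcs $\beta_i$ are either equal or non-overlapping. From the intervals $(u,u')$, extract a minimal subfamily with the same union. It splits into two families of disjoint intervals. Summing \eqref{eq:excursion} over this subfamily and using \eqref{eq:sites}, we get
\[
\widetilde\exc(\beta)\ge g_0\Bigl(\frac{\kappa W}{8\Delta}-k\Bigr)-2\delta_1W-8\Lambda k.
\]
This is larger than $k$ if $\delta_1=g_0\kappa/(32\Delta)$ and $K$ is large. The claim is proved.

\emph{(iv) The cost in probability.} Each $I_i$ contains $j\le L_i/\Delta+1$ sites. List the centers of their cubes, starting from $z_i$. The successive distances add up to at most $L_i+R_1+2j$. For any point $w$, the sum of $e^{-|w-w'|/\Delta}$ over all cube centers $w'$ is at most $C_\eta\Delta^d$. So there are at most $e^{(L_i+R_1+2j)/\Delta}(C_\eta\Delta^d)^j$ such lists. Hence $\cC$ belongs to a deterministic collection of cardinality at most
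\[
\exp\bigl(C_\eta(W/\Delta+k)\log\Delta\bigr).
\]
For $\cC$ in this collection, consider the following event $E_\cC$. The sets $\square\times[1-\eta/4,1]$, $\square\in\cC$, contain no point of $\omega$, and adding one point to each of them, at almost any positions, gives a medium in $F_Z$. Let $\lambda_0$ be the intensity of one of these sets. Conditioning on the process outside them gives $\PP(F_Z)\ge\lambda_0^{\#\cC}\PP(E_\cC)$. Therefore
\[
\PP(E_Z)\le\exp\bigl(C_\eta(W/\Delta+k)\log\Delta\bigr)\PP(F_Z)+e^{-(d+1)W}.
\]
The prefactor is at most $e^{\kappa W}$ when $\Delta$, and then $K$, are large.
\end{proof}

\subsection{The choice of a projection}\label{sec:proj}

We attach three more lengths to each vertex:
\[
r_i=\ell_i^{1-\kappa},\qquad a_i=\ell_i^{1-2\kappa},\qquad\rho_i=\ell_i^{1/2-2\kappa}.
\]
Let $\pi=(\tau,\tau')$ be the first two coordinates in an orthonormal basis of $\R^d$. Fix an integer $n_0\ge2/\kappa$ and set $\cB=\{10^{jn_0}:j=0,1,2,\dots\}$. For $1\le r\le\ell$, define
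\[
\cN(r,\ell)=\bigl\{w\in\R^d:\ |\tau(w)|\le r,\quad\dist(\tau'(w)/b,\Z)\le\tfrac25\ \text{ for all }b\in\cB\text{ with }b\ge\ell\bigr\}.
\]
The shear attached to $i$ will be supported in $z_i+\cN(3r_i,\ell_i)$. A full slab would be too large, since a geodesic might cross it at many distant places. A neighborhood of a single fiber of $\pi$ would be too expensive to specify. The set $\cN$ avoids both difficulties, because it involves only a small proportion of the decimal digits of $\tau'$.

\begin{definition}\label{def:good}
Let $n=2$ be the rank of $\pi$. Given $Z$, $\pi$ and a geodesic $\gamma$ from $x$ to $y$, a vertex $i$ is \emph{good} if:
\begin{description}
\item[(G1)] $z_j\notin z_i+\cN(3r_i,\ell_i)$ for all $j\ne i$ with $\ell_j\ge\ell_i$, roots included;
\item[(G2)] $|\gamma\cap(z_i+\cN(3r_i,\ell_i))|\le\ell_i$ and $|\gamma\cap(z_i+\cN(4L_i,\ell_i))|\le\ell_i^\kappa$;
\item[(G3)] $\#\{z\in\Sigma:\ |z-z_i|\le4\rho_i,\ |\pi(z-z_i)|\le6L_i\}\le\ell_i^\kappa\rho_i^{s-n}$.
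\end{description}
For a set $J$ of vertices, $G_{Z,\pi,J}$ is the event that $F_Z$ holds and that, for some geodesic from $x$ to $y$, all $i\in J$ are good.
\end{definition}

\begin{lemma}\label{lem:generic}
Let $d\pi$ be the law of $\pi$ for a uniformly distributed basis. For $K$ large,
\[
\PP(F_Z)\le2\int\sum_{J:\,W(J^c)\le\kappa W}\PP(G_{Z,\pi,J})\,d\pi .
\]
\end{lemma}

\begin{proof}
For $w\ne0$, the vector $\pi(w)/|w|$ has a bounded density on the unit disc, because $d\ge4$. Up to a null set, the condition $\dist(t/b,\Z)\le2/5$ excludes two values of one decimal digit of $t$. Different $b$ involve different digits. Using only the $b\in\cB\cap[\ell,|w|]$, we find $\nu=\nu(n_0)>0$ such that
\begin{equation}\label{eq:hit}
\int\mathbf 1\{w\in\cN(r,\ell)\}\,d\pi\le C\min\Bigl(1,\frac r{|w|}\Bigr)\min\Bigl(1,\frac\ell{|w|}\Bigr)^{\nu}.
\end{equation}
Fix $\omega$, a geodesic $\gamma$ and a vertex $i$. In what follows, probabilities and means refer to $\pi$.

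The points $z_j$ in (G1) are at distance at least $\ell_i$ from $z_i$. Apart from the roots, they are $\ell_i$-separated, and they lie near a regular path. By \eqref{eq:regular}, at most $CR/\ell_i$ of them belong to $B(z_i,R)$. Summing \eqref{eq:hit} over dyadic shells, we see that (G1) fails with probability at most $Cr_i/\ell_i$.

Likewise, \eqref{eq:regular} and \eqref{eq:hit} show that $|\gamma\cap(z_i+\cN(r,\ell_i))|$ has mean at most $CrL_i$.

Finally, $|\pi(w)|\le6L_i$ holds with probability at most $CL_i^2/|w|^2$. Since $s\ge2$, \eqref{eq:count} shows that the cardinality in (G3) has mean at most $CL_i^3\rho_i^{s-2}$.

By Markov's inequality, $i$ fails to be good with probability at most $CL_i^3\ell_i^{-\kappa}\le\kappa/2$. So the vertices that are not good have weight at most $\kappa W$ with probability at least $1/2$. Fubini's theorem concludes the proof.
\end{proof}

\subsection{Shears of the medium}\label{sec:shears}

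For a homeomorphism $\Phi$ of $\R^d$, let $\Phi\omega=\{(\Phi(X),m):(X,m)\in\omega\}$. If $\Phi$ preserves volume, then $\Phi\omega$ has the same law as $\omega$.

\begin{lemma}\label{lem:taylor}
For any $\omega$ and any path $\gamma$, there is a linear form $\mathcal L$ on Lipschitz vector fields with the following properties. With $\lambda(u)=\Lip(\Psi;B(\gamma(u),1))$, we have $|\mathcal L(\Psi)|\le C\int\lambda$. If $\Phi={\rm Id}+\Psi$ and $\Lip(\Psi)\le1/2$, then
\[
A_{\Phi\omega}(\Phi\circ\gamma)\le A_\omega(\gamma)+\mathcal L(\Psi)+C\int\lambda^2 .
\]
\end{lemma}

\begin{proof}
For each $u$, choose measurably $(X,m)\in\omega$ with $|\gamma(u)-X|\le1$ and $\xi(\gamma(u))=m\varphi(\gamma(u)-X)$. If $\xi(\gamma(u))=0$, take instead $m=0$ and $X=\gamma(u)$. Since $\sigma$ decreases in its first argument, the new integrand is at most
\[
\sigma\Bigl(m\varphi\bigl(\gamma-X+\Psi(\gamma)-\Psi(X)\bigr),\ \gamma'+(\Psi\circ\gamma)'\Bigr).
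\]
The increments $\Psi(\gamma)-\Psi(X)$ and $(\Psi\circ\gamma)'$ are linear in $\Psi$ and bounded by $\lambda(u)\le1/2$, while $|\gamma'|=1$. Apply Taylor's formula and integrate.
\end{proof}

\begin{proposition}\label{prop:shear}
Fix a skeleton, a projection $\pi$ and a set $J$ with $W(J^c)\le2\kappa W$. For $K$ large,
\[
\sum_Z\PP(G_{Z,\pi,J})\le C^k\exp\Bigl(-\Bigl(\frac{d-s}2-1-9d\kappa\Bigr)W\Bigr).
\]
\end{proposition}

\begin{proof}
\emph{(i) Records.} The \emph{record} of $Z$ consists of the integers $t_i=\lfloor\tau(z_i)\rfloor$ and, for each $i$ and each $b\in\cB$ with $b\le400\ell_i$, of the number $c_{i,b}\in\R/\Z$ obtained by rounding $\tau'(z_i)/b$ down to a multiple of $1/100$. For the roots, these quantities are defined for all $b$ and do not depend on $Z$. Given $t_{p(i)}$, there are at most $C\ell_i$ values of $t_i$. By the choice of $n_0$, there are at most $C\ell_i^\kappa$ values of $(c_{i,b})_b$. So there are at most $C^ke^{(1+\kappa)W}$ records. It suffices to prove that, for each of them,
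\begin{equation}\label{eq:record}
\sum_{Z\text{ with this record}}\PP(G_{Z,\pi,J})\le C^k\exp\Bigl(-\Bigl(\frac{d-s}2-8d\kappa\Bigr)W\Bigr).
\end{equation}
From now on, all configurations have the given record and satisfy (G1) for all $i\in J$. We may assume that there is at least one.

\emph{(ii) The shears.} For $b>400\ell_i$, set $c_{i,b}=c_{j,b}$, where $j$ is the nearest ancestor of $i$ with $b\le400\ell_j$. The scales at least double from a vertex to its parent, so $|z_i-z_j|\le b/100$. Thus, for all $b\in\cB$, $\tau'(z_i)/b$ is within $1/50$ of $c_{i,b}$ modulo $1$.

Let $\zeta_0:\R\to[0,1]$ be Lipschitz, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ outside $[-1,1]$. Let $\zeta_1:\R/\Z\to[0,1]$ be Lipschitz, equal to $1$ on $[-\frac1{50},\frac1{50}]$ and to $0$ outside $[-\frac1{10},\frac1{10}]$. For $i\in J$, set
\[
\psi_i(w)=\zeta_0\Bigl(\frac{\tau(w)-t_i}{r_i}\Bigr)\inf_{b\in\cB,\ b\ge\ell_i}\zeta_1\Bigl(\frac{\tau'(w)}b-c_{i,b}\Bigr).
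\]
This function is determined by the record, depends only on $\pi(w)$, and is $C/r_i$-Lipschitz. Let $S_i$ be the $1$-neighborhood of its support. For every configuration, $\psi_i(z_i)=1$ and $S_i\subset z_i+\cN(3r_i,\ell_i)$. By (G1),
\begin{equation}\label{eq:triangular}
\psi_i(z_j)=0\quad\text{if }j\ne i\text{ and }\ell_j\ge\ell_i,\text{ roots included.}
\end{equation}
Moreover, $S_i\cap S_j=\emptyset$ for distinct $i,j\in J$ of the same scale. Otherwise we would have $z_j-z_i\in\cN(3r_i,\ell_i)$.

Let $V=\ker\pi$, which has dimension $d'=d-n$. For $\theta\in V^J$, define
\[
\Phi_\theta(w)=w+\sum_{i\in J}\psi_i(w)\theta_i,\qquad\|\theta\|^2=\sum_{i\in J}\frac{|\theta_i|^2}{\rho_i^2}.
\]
The map $\Phi_\theta$ translates each fiber of $\pi$ into itself. Hence it preserves volume and $\Phi_\theta\circ\Phi_{\theta'}=\Phi_{\theta+\theta'}$. By \eqref{eq:triangular}, it fixes $x$ and $y$. Let $\Theta=\{\theta:|\theta_i|\le a_i\text{ for all }i\in J\}$. The left side of \eqref{eq:record} is the expectation of $|\mathcal S|/|\Theta|$, where
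\[
\mathcal S=\{(\theta,Z):\ \theta\in\Theta,\ \Phi_\theta\omega\in G_{Z,\pi,J}\}
\]
is measured with the product of Lebesgue measure and counting measure. We now bound $|\mathcal S|$ for every fixed $\omega$.

\emph{(iii) Partition of $\mathcal S$ into classes.} For each $(\theta,Z)\in\mathcal S$, choose a geodesic $\gamma$ of the medium $\Phi_\theta\omega$ as in Definition \ref{def:good}. Write $A_\theta$, $T_\theta$ and $\exc_\theta$ for the quantities in this medium. Let $\theta'\in\Theta$, $h=\theta'-\theta$ and $\Psi=\sum_i\psi_ih_i$. Then
\[
\Lip(\Psi;B(w,1))\le C\sum_{i\in J}\frac{|h_i|}{r_i}\mathbf 1_{S_i}(w),
\]
and the sum has at most one nonzero term per scale. Since $|h_i|/r_i\le2\ell_i^{-\kappa}$, the field $\Psi$ and all its partial sums are $\frac12$-Lipschitz for $K$ large. By the Cauchy-Schwarz inequality and (G2), the quadratic term of Lemma \ref{lem:taylor} is at most
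\[
C\sum_{i\in J}\ell_i^{\kappa}\frac{|h_i|^2}{r_i^2}\,|\gamma\cap S_i|\le C\sum_{i\in J}\ell_i^{-1+3\kappa}|h_i|^2\le\|h\|^2 .
\]
So there is $g\in V^J$, independent of $\theta'$, with $|g_i|\le C\ell_i/r_i=C\ell_i^\kappa$ and
\begin{equation}\label{eq:semiconcave}
A_{\theta'}(\Phi_h\circ\gamma)\le T_\theta(x,y)+g\cdot h+\|h\|^2 .
\end{equation}
Set $q_i=g_i-3\theta_i/\rho_i^2$, so that $|q_i|\le C\ell_i^{2\kappa}$. Let $(\theta',Z')$ be another element of $\mathcal S$, with associated $\gamma'$, $g'$, $q'$. Adding \eqref{eq:semiconcave} to the symmetric inequality gives
\begin{equation}\label{eq:minty}
\exc_{\theta'}(\Phi_h\circ\gamma)+\exc_\theta(\Phi_{-h}\circ\gamma')+\|h\|^2\le(q-q')\cdot h .
\end{equation}

Cut the range of each $q_i$ into cubes of diameter $1/\rho_i$. This divides $\mathcal S$ into at most
\[
\prod_{i\in J}C(\ell_i^{2\kappa}\rho_i)^{d'}=\prod_{i\in J}C(a_i/\rho_i)^{d'}
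\]
groups. Within a group, the right side of \eqref{eq:minty} is at most $\sqrt k\,\|h\|$, whence
\begin{equation}\label{eq:class}
\|h\|^2\le k,\qquad\exc_{\theta'}(\Phi_h\circ\gamma)\le k .
\end{equation}
Now cut the range of each $\theta_i$ into cubes of diameter $\rho_i$. The first inequality in \eqref{eq:class} gives $\sum_i|h_i|/\rho_i\le k$, so a group meets at most $C^k$ products of such cubes. We obtain a partition of $\mathcal S$ into at most
\begin{equation}\label{eq:number}
C^k\,|\Theta|\prod_{i\in J}\rho_i^{-d'}
\end{equation}
\emph{classes}. Within a class, \eqref{eq:class} holds and $|h_i|\le\rho_i$ for all $i\in J$.

\emph{(iv) The size of a class.} Fix one element $(\theta,Z)$ of a class, with its geodesic $\gamma$. For $i\in J$, consider the times $u$ such that $|\pi(\gamma(u)-z_i')|\le2L_i$ for some configuration $Z'$. Since $Z'$ and $Z$ have the same record, $B(\gamma(u),1)\subset z_i+\cN(4L_i,\ell_i)$ for these times. By (G2), all these points $\gamma(u)$ lie within distance $1$ of a set $\mathcal P_i$ with $\#\mathcal P_i\le2\ell_i^\kappa$.

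Let $(\theta',Z')$ be any element of the class, and $h=\theta'-\theta$. The medium $\Phi_{\theta'}\omega$ belongs to $F_{Z'}$. By \eqref{eq:class}, the path $\Phi_h\circ\gamma$ meets $B(z_i',2L_i)$ for all $i$ in a set $J'\subset J$ with $W((J')^c)\le3\kappa W$. Thus, for each $i\in J'$, there is $P\in\mathcal P_i$ such that
\[
|\pi(z_i'-P)|\le3L_i,\qquad|\Phi_{-h}(z_i')-P|\le CL_i .
\]
Fix a total order $\prec$ on the vertices in which larger scales come first. By \eqref{eq:triangular}, $\Phi_{-h}(z_i')=z_i'-h_i-\sum_{j\prec i}\psi_j(z_i')h_j$, where $j$ runs over $J$. The last sum is a $\frac12$-Lipschitz function of $\pi(z_i')$. Therefore
\begin{equation}\label{eq:locate}
|z_i'-h_i-Y|\le CL_i,\qquad\text{where }Y=P+\sum_{j\prec i}\psi_j(P)h_j .
\end{equation}
The point $Y$ depends only on $P$ and on the earlier variables.

We fix $J'$, which has at most $2^k$ values, and bound the measure of the possible pairs $(z_i',h_i)$ given the earlier ones.
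\begin{itemize}
\item Let $i\in J'$ and fix $P$. By \eqref{eq:locate}, $z_i'$ belongs to the set of $z\in\Sigma$ with $|z-Y|\le2\rho_i$ and $|\pi(z-P)|\le3L_i$. Since $z_i'$ satisfies (G3), this set has at most $\ell_i^\kappa\rho_i^{s-n}$ points. Given $z_i'$, \eqref{eq:locate} confines $h_i$ to a ball of radius $CL_i$. Summing over $P$, the measure is at most $\ell_i^{3\kappa}\rho_i^{s-n}$.
\item For $i\in J\setminus J'$, the point $z_i'$ is within $2\ell_i$ of its parent, so the measure is at most $C\ell_i^d\rho_i^{d'}$.
\item For $i\notin J$, there is no variable $h_i$, and there are at most $C\ell_i^d$ points $z_i'$.
\end{itemize}
By Fubini's theorem, the product of these bounds, summed over $J'$, dominates the outer measure of the class. Multiplying by \eqref{eq:number} and using $n+d'=d$, we get
\[
\frac{|\mathcal S|}{|\Theta|}\le C^k\max_{J'}\ \prod_{i\in J'}\ell_i^{3\kappa}\rho_i^{-(d-s)}\prod_{i\notin J'}\ell_i^d\le C^k\exp\Bigl(-\frac{d-s}2W+8d\kappa W\Bigr).
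\]
This proves \eqref{eq:record}.
\end{proof}

\subsection{End of the proofs}\label{sec:end}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Combine Lemmas \ref{lem:robust} and \ref{lem:generic} with Proposition \ref{prop:shear}. There are at most $2^k$ sets $J$ and $C^ke^{dW}$ configurations, so
\[
\sum_Z\PP(E_Z)\le C^k\exp\Bigl(-\Bigl(\frac{d-s}2-1-10d\kappa\Bigr)W\Bigr)+C^ke^{-W}\le C^ke^{-\vartheta W}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:metric}]
There are at most $4^{k+2}$ ordered forests with two roots and $k$ other vertices. By Proposition \ref{prop:main}, the probability that $E_Z$ occurs for some skeleton of size $k$ and some $Z$ is at most
\begin{equation}\label{eq:sum}
4^{k+2}\Bigl(C\sum_{j\ge0}(2^jK)^{-\vartheta}\Bigr)^k\le2^{-k},
\end{equation}
provided $K$ is large. We now fix $K$.

Let $\gamma$ be a minimizer for $T^\delta(x,y)$, and let $\Sigma_\gamma$ be the finite set of $z\in\Sigma$ such that $\gamma$ meets $B(z,R_1)$. We build a configuration from the roots $x,y$. Let $\ell$ decrease in $\{K,2K,\dots\}$, from a value so large that $\Sigma_\gamma\subset B(x,\ell/2)$ down to $K$. At stage $\ell$, add points of $\Sigma_\gamma$ one at a time, each at distance at least $\ell$ from all the points already selected, for as long as possible. Give them the scale $\ell$. Each of them is within $2\ell$ of a point selected before this stage, which we take as its parent.

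Let $k\ge0$ be the number of points added. Every point of $\Sigma_\gamma$ is within $K$ of a selected point. By \eqref{eq:regular} and \eqref{eq:count},
\[
|\gamma\cap\Omega|\le2Q(K+R_1)(k+2).
\]
We also have $A(\gamma)-\delta\Lambda|\gamma\cap\Omega|\le T^\delta(x,y)\le T(x,y)\le A(\gamma)$. So both $\exc(\gamma)$ and $T(x,y)-T^\delta(x,y)$ are at most $\delta\Lambda|\gamma\cap\Omega|$. Choose $\delta$ small in terms of $K$ and $\delta_1$. Then $T(x,y)-T^\delta(x,y)\le k+2$, and $\exc(\gamma)\le\delta_1W$ whenever $k\ge1$. In the latter case $E_Z$ occurs. From \eqref{eq:sum},
\begin{equation}\label{eq:pair}
\PP\bigl(T(x,y)-T^\delta(x,y)>t\bigr)\le C2^{-t}.
\end{equation}
Both $T$ and $T^\delta$ are $\Lambda$-Lipschitz in each variable. A union bound over pairs of lattice points gives \eqref{eq:metric}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $T_\eps(x,y)$ be the minimal time needed to go from $x$ to $y$ in the control problem associated with $H_\eps$, see the appendix. By \eqref{eq:defect}, these functions are equi-Lipschitz. In view of Lemma \ref{lem:app}, it suffices to show that $T_\eps(x,y)\to\mu(y-x)$.

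The sets $\lambda\cM$, $\lambda>0$, satisfy \eqref{eq:assouad} with the same constants. Apply Theorem \ref{th:metric} to them, with $R_0+1$ in place of $R_0$, and call $\delta_*$ the resulting $\delta$. By the Borel-Cantelli lemma, the following holds almost surely for all large integers $N$: for every $\lambda\in N^{-2}\Z\cap[1,N]$, the supremum in \eqref{eq:metric} for the set $\lambda\cM$ is at most $\sqrt N$.

Let $x,y\in B_R$ with $R\ge1$. Take $N=\lceil R/\eps\rceil$, and $\lambda$ as above with $|\lambda-1/\eps|\le N^{-2}$. After dilation by $1/\eps$, an optimal trajectory for $T_\eps(x,y)$ stays in a ball of radius $O(N)$. In that ball, the $R_0$-neighborhood of $\cM/\eps$ lies in the $(R_0+1)$-neighborhood of $\lambda\cM$. Since $(1+\delta_*)^{-1}\ge1-\delta_*$, we obtain
\[
T_\eps(x,y)\ge\eps T(x/\eps,y/\eps)-\eps\sqrt N .
\]
With \eqref{eq:shape}, this gives $\liminf T_\eps(x,y)\ge\mu(y-x)$.

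For the converse, suppose first that the segment $[x,y]$ avoids $\cM$. Cut it into pieces so short that the rescaled background geodesics joining their ends stay at a fixed positive distance from $\cM$. Then \eqref{eq:shape} gives $\limsup T_\eps(x,y)\le\mu(y-x)$. The Hausdorff dimension of $\cM$ is less than $d-1$, so almost every translate of a given segment avoids $\cM$. The general case follows by equicontinuity.
\end{proof}

\section{Generalizations}\label{sec:gen}

\subsection{Straight defects in dimension four}

\begin{theorem}\label{th:four}
The conclusions of Theorems \ref{th:main} and \ref{th:metric} hold if $d=4$ and $\cM$ is contained in a finite union of lines. The constants depend on the law of the background, on $R_0$ and on the number of lines.
\end{theorem}

Together with Theorem \ref{th:main}, this covers all finite unions of polyhedra of codimension at least three, in every dimension $d\ge4$.

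A projection of rank two would leave only two directions for the shears. We therefore use rank one, so that the sets $\cN$ become slabs. We must then show that geodesics do not return to a slab far from a contact. The argument is in the spirit of C.~Newman's straightness estimate \cite{Ne}. His curvature assumption is replaced by the smoothness of $\mu$, which we obtain by the method of \cite{BD}.

\subsubsection{Crossing of a slab}

We use \cite[Theorem 1]{ACS}, which applies because $H$ is stationary with finite range of dependence, convex, coercive, uniformly Lipschitz for bounded $p$, and $H(y,p)\ge H(y,0)=0$. It implies that, for $|y-x|>1$ and $t>0$,
\begin{equation}\label{eq:acs}
\begin{aligned}
\PP\bigl(T(x,y)\le\mu(y-x)-t\bigr)&\le e^{-ct^2/|y-x|},\\
\PP\bigl(T(x,y)\ge\mu(y-x)+t\bigr)&\le e^{-ct^2/|y-x|}\quad\text{if }t\ge C|y-x|^{3/4}.
\end{aligned}
\end{equation}

\begin{lemma}
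The function $\mu$ is differentiable at every $v\ne0$. For all $w\in\R^d$, and all $p$ such that $p\cdot w'\le\mu(w')$ for every $w'$,
\begin{equation}\label{eq:smooth}
\mu(v+w)\le\mu(v)+D\mu(v)\cdot w+C\frac{|w|^2}{|v|},\qquad|v|\,|p-D\mu(v)|^2\le C\bigl(\mu(v)-p\cdot v\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $|v|=1$, $w\perp v$ and $|w|\le1/2$. Apply Lemma \ref{lem:taylor} to a geodesic from $0$ to $Nv$, with $\Psi(y)=\pm(v\cdot y)w$. Add the two inequalities, take expectations, divide by $N$ and let $N\to\infty$. This gives $\mu(v+w)+\mu(v-w)\le2\mu(v)+C|w|^2$. By convexity, the first inequality in \eqref{eq:smooth} follows for such $w$, with any subgradient in place of $D\mu(v)$. Homogeneity extends it to all small $w$, and Lipschitz continuity to all $w$. In particular, $\mu$ is differentiable at $v$. For the second inequality, bound $\mu(v+w)$ from below by $p\cdot(v+w)$ and optimize in $w$.
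\end{proof}

Fix a unit vector $e$. Set $p_*=D\mu(e)$ and $\tau(w)=p_*\cdot w/|p_*|$, so that $\tau(e)\ge\Lambda^{-2}$. For $z\in\R e$ and $z'=z+\ell e$ with $\ell\ge1$, let $S$ be the slab $\{\tau(z)\le\tau\le\tau(z')\}$.

\begin{lemma}\label{lem:slab}
There is a random variable $b_S\ge1$ which depends only on the restriction of $\xi$ to $S$ and satisfies $\PP(b_S>t)\le Ce^{-ct}$, with the following property. For every $r\ge1$, any geodesic from $B(z,r)$ to $B(z',r)$ has length at most $C(b_S+r)$ outside $S_r=\{\tau(z)+r\le\tau\le\tau(z')-r\}$.
\end{lemma}

\begin{proof}
\emph{(i) Definition of $b_S$.} Let $T_S$ be the minimal travel time along paths in $S$. For a large constant $C_0$, let $b_S$ be the least integer $b\ge1$ such that
\begin{equation}\label{eq:slab}
|T_S(w,w')-\mu(w'-w)|\le C_0b^{1/5}R^{4/5}
\end{equation}
whenever $1\le R\le4\Lambda^2\ell$ and $w,w'$ both lie in $S\cap B(z,R)$, or both in $S\cap B(z',R)$. The inequality is trivial for $R\le b$, and it is enough to check it for dyadic $R/b$, with a smaller constant.

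Let $b$ be large and $R\ge b$. Set $\eta=(b/R)^{1/5}$ and $h=c\eta R$, with $c$ so small that $S$ has width at least $4\Lambda^2h$. At a cost $Ch$, we may take $w,w'$ in an $h$-separated set of at most $C\eta^{-d}$ points of $S$, all at distance at least $\Lambda^2h$ from $\partial S$. By \eqref{eq:acs}, the bound $T_S\ge T\ge\mu-\eta R$ fails for a given pair with probability at most $e^{-c\eta^2R}$.

For the upper bound, cut $[w,w']$ into at most $C/\eta$ pieces of length between $h/2$ and $h$. The geodesics joining their ends stay in $S$. Since $\eta^4h=cb$ is large, \eqref{eq:acs} shows that $T\le\mu+\eta h$ on each piece, except with probability $e^{-c\eta^2h}$.

So \eqref{eq:slab} fails at scale $R$ with probability at most $C(R/b)^C\exp(-cb(R/b)^{2/5})$. Summing over dyadic $R/b$ gives the tail bound.

\emph{(ii) The crossing.} Set $b=b_S+r$ and $\mathcal E(R)=b^{1/5}R^{4/5}$. Let $\gamma$ be a geodesic from $x\in B(z,r)$ to $y\in B(z',r)$. If $\ell\le C_1b$, for a large $C_1$ fixed below, the total length of $\gamma$ is at most $Cb$. Otherwise $\gamma$ contains an arc that crosses $S_r$ without leaving it, from a point $w$ of its first face to a point $w'$ of its second face. Set $D=|w-z|$ and $D'=|w'-z'|$. Since $\gamma$ is regular, it suffices to prove that $D,D'\le Cb$.

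By \eqref{eq:slab},
\[
\frac{D+D'-2r}\Lambda+\mu(w'-w)-C\mathcal E(\ell)\le T(x,y)\le\mu(z'-z)+C\mathcal E(\ell).
\]
Moreover $\mu(z'-z)=p_*\cdot(w'-w)+2r|p_*|$. Hence both $D+D'$ and $\mu(w'-w)-p_*\cdot(w'-w)$ are at most $C\mathcal E(\ell)\le CC_1^{-1/5}\ell$. In particular $|w'-w|$ is comparable to $\ell$, and \eqref{eq:smooth} gives $|D\mu(w'-w)-p_*|\le C(b/\ell)^{1/10}$.

Assume that $D\ge b$. Let $R_j=2^{-j}|w'-w|$ and $w_0=w'$. For $j\ge1$, let $w_j$ be the first point of the crossing arc at distance $R_j$ from $w$. Set $v_j=w_j-w$. Travel times are additive along the arc, so as long as $R_j\ge D$, \eqref{eq:slab} gives
\[
\mu(v_{j+1})+\mu(v_j-v_{j+1})\le\mu(v_j)+C\mathcal E(R_j).
\]
Hence $\mu(v_{j+1})-D\mu(v_j)\cdot v_{j+1}\le C\mathcal E(R_j)$. By \eqref{eq:smooth}, $|D\mu(v_{j+1})-D\mu(v_j)|\le C(b/R_j)^{1/10}$. Summing, we find $|D\mu(v_j)-p_*|\le C(b/R_j)^{1/10}$.

Now compare the part of $\gamma$ from $x$ to $w_j$ with a path through $z$:
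\[
\frac{D-r}\Lambda+\mu(v_j)\le\mu(v_j+w-z)+C\mathcal E(R_j).
\]
Since $p_*\cdot(w-z)=r|p_*|$, the first inequality in \eqref{eq:smooth} yields
\[
D\le C\mathcal E(R_j)+C(b/R_j)^{1/10}D+CD^2/R_j .
\]
Choose $j$ with $C_2D\le R_j\le2C_2D$, where $C_2$ is so large that the last two terms add up to at most $D/2$. This is possible when $C_1$ is large. We obtain $D\le Cb^{1/5}D^{4/5}$, that is, $D\le Cb$. The argument for $D'$ is symmetric.
\end{proof}

\subsubsection{Proof of Theorem \ref{th:four}}

Theorem \ref{th:main} follows from Theorem \ref{th:metric} as before, so we prove the latter. If $\Omega$ is contained in the union of tubes $\Omega_1,\dots,\Omega_{j_0}$, then $1-(\delta/j_0)\mathbf 1_\Omega$ is at least the average of the functions $1-\delta\mathbf 1_{\Omega_j}$. It is thus enough to treat one line. By stationarity we take $\cM=\R e$, $\Sigma=\Z e$ and $s=1$.

By considering the first and last points of a minimizer in $\Omega$, we reduce \eqref{eq:metric} to \eqref{eq:pair} for $x,y\in\Sigma$. We may assume that $|y-x|\ge K$. After changing $e$ into $-e$ if necessary, $y-x$ is a positive multiple of $e$.

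We use the projection $\pi=\tau$, of rank $n=1$, and drop all conditions and factors that involve $\tau'$. Thus $\cN(r,\ell)=\{|\tau|\le r\}$. Lemma \ref{lem:robust} and Proposition \ref{prop:shear} keep the same proofs. It remains to replace Lemma \ref{lem:generic} by
\begin{equation}\label{eq:replace}
\PP(F_Z)\le\sum_{J:\,W(J^c)\le2\kappa W}\PP(G_{Z,\tau,J})+e^{-(d+1)W}.
\end{equation}
Indeed, the additional term contributes at most $C^ke^{-(1-\kappa)W}$ to the sum in Proposition \ref{prop:main}. Since $\tau(e)\ge\Lambda^{-2}$, conditions (G1) and (G3) always hold for $K$ large. We turn to (G2).

Any set of vertices lying between $x$ and $y$ cuts $\{\tau(x)\le\tau\le\tau(y)\}$ into at most $k+1$ slabs $S$, of width larger than $2$. The variables $b_S$ of the even slabs are independent, and so are those of the odd slabs. By the Cauchy-Schwarz inequality, $\mathbb E\exp(c\sum_Sb_S)\le C^{k+1}$. Hence, outside an event of probability $e^{-(d+1)W}$, we have $\sum_Sb_S\le CW$ for every such set of vertices.

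Assume this bound and $F_Z$, and let $\gamma$ be a geodesic from $x$ to $y$. It misses a set of weight at most $\kappa W$. Use the slabs determined by the vertices between $x$ and $y$ that it visits. For each of these vertices choose a time of visit, and for $x$ and $y$ choose the initial and final times. The times $u_S,u_S'$ chosen for the first and second faces of $S$ define an arc $\gamma_S=\gamma|_{[u_S,u_S']}$, taken to be empty if $u_S>u_S'$. These arcs cover $\gamma$. Lemma \ref{lem:slab} applies to $\gamma_S$ for all radii at least $r_S$, where $\sum_Sr_S\le CW$.

Let $\varrho$ be the image under $\tau$ of arc length on the sets $\gamma_S\setminus S$, to which we add a mass $C(b_S+r_S)$ at both ends of each interval $\tau(S)$. Then $\varrho(\R)\le CW$. We claim that for every visited vertex $i$ and every $r\ge1$, with $I=[\tau(z_i)-r,\tau(z_i)+r]$,
\begin{equation}\label{eq:maximal}
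|\gamma\cap\tau^{-1}(I)|\le Cr+\varrho(I).
\end{equation}
The parts $\gamma_S\setminus S$ are accounted for by $\varrho$. If $\tau(S)\subset I$, the length of $\gamma_S$ is at most $C(|\tau(S)|+r_S)$. At most two other intervals $\tau(S)$ meet $I$. Each has an end in $I$ and meets $I$ only within distance $r$ of that end. For these, we use Lemma \ref{lem:slab} with radius $r_S+2r$. This proves \eqref{eq:maximal}.

Let $M_i=\sup_{r\ge1}\varrho(I)/r$. The numbers $\tau(z_i)$ are $2$-separated, so the weak type maximal inequality shows that the $j$-th largest $M_i$ is at most $CW/j$. Hence $\sum_i\log^+M_i\le k\log(CW/k)$. The visited vertices with $M_i>\ell_i^{\kappa/2}$ therefore have weight at most $(2/\kappa)k\log(CW/k)$. This is at most $\kappa W$ for $K$ large, because $W/k\ge\log K$. By \eqref{eq:maximal}, all other visited vertices satisfy (G2). This proves \eqref{eq:replace} and the theorem.\qed

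\subsection{A defect of arbitrary strength near a half-line}

\subsubsection{Setting}

Let $d\ge4$, $\cM_1=\{te_1:t<0\}$ and $\cM=\cM_1\cup\{0\}$. Let $\chi:[0,\infty)\to[0,1]$ be Lipschitz and nonincreasing, with $\chi(0)=1$ and $\chi=0$ on $[R_0,\infty)$. For $\delta\ge0$, consider
\[
H_\eps(x,p)=\Bigl(1+\delta\chi\bigl(\dist(x,\cM)/\eps\bigr)\Bigr)H(x/\eps,p).
\]
Let $\widehat T$ be the travel time for $\eps=1$ when $\cM$ is replaced with the whole axis $\R e_1$. By the subadditive ergodic theorem, the limits $\mu^\delta(v)=\lim_{N\to\infty}\widehat T(0,Nv)/N$, $v\in\R e_1$, exist almost surely and are deterministic. The effective tangential Hamiltonian is
\[
\overline H_{1,T}(p_1)=\max\{-p_1t:\ \mu^\delta(te_1)\le1\}.
\]

\subsubsection{Effective behaviour as $\eps\to0$}

\begin{theorem}\label{th:transition}
For each $\delta\ge0$, almost surely, $u_\eps$ converges locally uniformly to a deterministic function $u$ with the following properties.
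\begin{enumerate}
\item $u$ is a viscosity solution of $\alpha u+\overline H(Du)=f$ in $\R^d\setminus\cM$.
\item If $\phi\in C^1(\R^d)$ and $u-\phi$ has a local minimum at $x\in\cM$, then
\[
\alpha u(x)+\max\bigl(\overline H_{1,T}(\partial_1\phi(x)),\overline H(D\phi(x))\bigr)\ge f(x).
\]
\item $u|_{\cM_1}$ is a viscosity subsolution of $\alpha u+\overline H_{1,T}(\partial_1u)=f$, and $\alpha u(0)\le f(0)$.
\end{enumerate}
Moreover, there is $\delta_c\in(0,\infty)$ such that $u=\overline u$ for all $f$ if $\delta\le\delta_c$, whereas $u\ne\overline u$ for some $f$ if $\delta>\delta_c$.
\end{theorem}

Properties 1--3 form a stratified problem of the kind obtained in \cite{AL2}. In a homogeneous background, $\mu^\delta=\mu/(1+\delta)$ on the axis, and the threshold is zero.

\begin{proof}
For $a<b\le0$, almost surely $\eps\widehat T(ae_1/\eps,be_1/\eps)\to\mu^\delta((b-a)e_1)$. The upper bound follows by cutting the segment into blocks of fixed length and applying Birkhoff's theorem. The lower bound follows from $\widehat T(w,w')\ge\widehat T(w,0)-\widehat T(w',0)$. The opposite direction is similar, and the convergence is locally uniform by equicontinuity.

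We claim that $T_\eps(x,y)$ converges to
\[
D(x,y)=\min\Bigl(\mu(y-x),\ \inf_{x',y'\in\cM}\bigl[\mu(x'-x)+\mu^\delta(y'-x')+\mu(y-y')\bigr]\Bigr).
\]
For the lower bound, cut an optimal trajectory at its first and last points within distance $\eps R_0$ of $\cM$, if there are any. Apply \eqref{eq:shape} to the outer arcs, and bound the middle arc from below with $\widehat T$. For the upper bound, use \eqref{eq:shape} and $T_\eps\le\eps T(\cdot/\eps,\cdot/\eps)$. For $x',y'\in\cM_1$, cut $[x',y']$ into pieces so short that the corresponding optimal paths for $\widehat T$ stay in $\{y_1<0\}$, where the two media agree.

By Lemma \ref{lem:app}, $u_\eps\to u=u_D$. Straight motions with $\mu(v)\le1$ are $D$-admissible. So are motions in $\cM$ with $\mu^\delta(v)\le1$, including rest at the origin. The dynamic programming principle then gives the subsolution inequalities. Conversely, along a $D$-admissible curve, $(\gamma(t)-\gamma(0))/t$ lies in the convex hull of $\{\mu\le1\}$ and $\{v\in\R e_1:\mu^\delta(v)\le1\}$. It lies in $\{\mu\le1\}$ if $\gamma(0)\notin\cM$ and $t$ is small. The same principle then gives the supersolution inequalities.

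The functions $\delta\mapsto\mu^\delta(\pm e_1)$ are nonincreasing. They are continuous, since the speeds for $\delta<\delta'$ differ by a factor at most $(1+\delta')/(1+\delta)$. They are at most $\Lambda/(1+\delta)$. By Theorem \ref{th:metric} or \ref{th:four} applied to the axis, they equal $\mu(\pm e_1)$ for small $\delta>0$. Let $\delta_c$ be the largest $\delta$ for which both equalities hold.

If $\delta\le\delta_c$, then $D(x,y)=\mu(y-x)$ and $u=\overline u$. If $\delta>\delta_c$, take $x,y\in\cM_1$ with $\mu^\delta(y-x)<\mu(y-x)$, and $f=-(1-|\cdot-y|/r)^+$. For $r$ small,
\[
\alpha u(x)\le-e^{-\alpha\mu^\delta(y-x)}<-e^{-\alpha(\mu(y-x)-\Lambda r)}\le\alpha\overline u(x).\qedhere
\]
\end{proof}

\subsection{Perspectives}

The number two in our condition on the codimension comes from the diffusive length $\rho_i\approx\ell_i^{1/2}$. Geodesics are expected to wander superdiffusively, at least in low dimensions, so we do not claim that this condition is necessary. According to \cite{TL,HN}, a line in $\R^3$ should also have a positive threshold, while a line in $\R^2$ should not. Neither statement follows from the present argument.

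Theorem \ref{th:metric} also applies to each energy level $E>1$ of a mechanical Hamiltonian $\frac12|p|^2+\xi(y)$, by taking $\sigma(t,v)=\sqrt{2(E-t)}\,|v|$. It would be interesting to describe the threshold as a function of $E$.

\appendix
\section{From travel times to value functions}

The solution $u_\eps(x)$ of \eqref{eq:hj} is the infimum of $\int_0^\infty e^{-\alpha t}f(\gamma(t))\,dt$ over the trajectories that start at $x$ and satisfy $-p\cdot\gamma'\le H_\eps(\gamma,p)$ for all $p$, see \cite{BCD}. Let $T_\eps(x,y)$ be the least time in which such a trajectory reaches $y$.

Given $D:\R^d\times\R^d\to[0,\infty)$, call a curve \emph{$D$-admissible} if $D(\gamma(t),\gamma(t'))\le t'-t$ for all $t<t'$. Let $u_D(x)$ be the infimum of the same integral over the $D$-admissible curves that start at $x$. When $D(x,y)=\mu(y-x)$, we have $u_D=\overline u$.

\begin{lemma}\label{lem:app}
Assume \eqref{eq:defect} for some $\delta$. If $T_\eps\to D$ locally uniformly, then $u_\eps\to u_D$ locally uniformly.
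\end{lemma}

\begin{proof}
Let $x_\eps\to x$. Nearly optimal trajectories for $u_\eps(x_\eps)$ are equi-Lipschitz, and their limit points are $D$-admissible. Hence $\liminf u_\eps(x_\eps)\ge u_D(x)$.

Conversely, let $\gamma$ be $D$-admissible with $\gamma(0)=x$, and let $h>0$. Join $x_\eps,\gamma(h),\gamma(2h),\dots$ by time-optimal trajectories, resting whenever a leg takes less than $h$. On bounded time intervals, each leg takes time $h+o(1)$, and the resulting trajectory stays within $Ch+o(1)$ of $\gamma$. Letting $\eps\to0$ and then $h\to0$ gives $\limsup u_\eps(x_\eps)\le u_D(x)$.
\end{proof}

\end{document}
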